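# Constant-factor approximation of ℓ∞ closest pair requires superlinear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Strong Exponential Time Hypothesis, we prove that for every integer $C\ge1$, approximating the closest pair among $N$ points in $\ell_\infty$ within a factor of $C$ requires time $N^{1+\Omega(1/C^3)}$, even in dimension $N^{o(1)}$.

## 1 Introduction

In the closest pair problem we are given $N$ points in $\mathbb R^d$ and must find two at minimum distance. In the bichromatic version the points have two colors, and the pair must contain one of each. The latter is the offline form of nearest neighbor search.

For the $\ell_\infty$ norm, Indyk [Ind01] gave a nearest neighbor data structure with approximation $O(\log_{1+\rho}\log d)$ and space roughly $dN^{1+\rho}$. This trade-off is optimal for decision trees and for data structures with a constant number of probes [ACP08].

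Lower bounds against general algorithms are conditional, usually on the Strong Exponential Time Hypothesis (SETH), and they stop at small factors. In $\ell_\infty$, nearly quadratic time is needed below factor $3$ in the bichromatic case [Ind01, Wil05, KS20], and below factor $2$ in the monochromatic case [DKL19]. In $\ell_1$ and $\ell_2$, distributed PCPs [ARW17] give hardness for factors close to $1$ [Rub18, KM20].

Rubinstein [Rub18, Section 1.3.1] asked whether near-linear time can be ruled out for every constant factor. He also identified an obstacle at factor $3$ that is present in every metric, the *triangle inequality barrier*. Ko and Song [KS20, Theorem 3.9] formalized it for gadget reductions from Orthogonal Vectors. To our knowledge, SETH was not known to imply a superlinear lower bound for any factor of $3$ or more, in any norm.

We overcome this barrier and answer the question for $\ell_\infty$.

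**Theorem 1 (Main result).** *Assume SETH, and let $C\ge1$ be an integer. No algorithm approximates monochromatic or bichromatic closest pair in $\ell_\infty^d$ within a factor of $C$ in time $N^{1+1/(4C^3)}\cdot\mathrm{poly}(d)$. For $C=3$, every exponent below $1+1/55$ is ruled out.*

The hard instances have dimension $N^{o(1)}$. With a smaller exponent, the dimension can be lowered to $2^{(\log N)^\gamma}$ for any constant $\gamma>0$.

#### Implications for nearest neighbor search and other metrics

**Corollary 2.** *Assume SETH, let $C\ge 1$ be an integer, and let $\delta=1/(4C^3)$.*

1. *No data structure for $C$-approximate nearest neighbor search in $\ell_\infty^d$ has both preprocessing time $N^{1+\delta}\mathrm{poly}(d)$ and query time $N^{\delta}\mathrm{poly}(d)$.*
2. *Theorem 1 also holds for $d$-element subsets of the real line under Hausdorff distance, and for $d$-vertex curves on the line under discrete Fréchet distance.*
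3. *For every $\gamma>0$ there is $\delta'>0$ such that $C$-approximate closest pair in $\ell_p^d$, with $p\ge(\log N)^\gamma$, cannot be solved in time $N^{1+\delta'}\mathrm{poly}(d)$.*

#### What remains open

Rubinstein's formal Open Question 3 asks for superlinear hardness at factor $3$ in the *Euclidean* norm. We do not prove this. Two of our far points may differ substantially in only a tiny fraction of their coordinates, which $\ell_2$ does not detect. We also do not obtain polylogarithmic dimension, and we do not claim that our exponent is optimal.

### High-level technical overview

The standard reduction [Wil05] creates one point for each half of an assignment, and makes two points close when their halves satisfy the formula. Suppose that $(\alpha_1,\beta_1)$, $(\alpha_2,\beta_1)$ and $(\alpha_2,\beta_2)$ are each at distance at most $1$. Then $(\alpha_1,\beta_2)$ is at distance at most $3$, whether or not it is satisfying. This is the barrier. It arises because the assignments are the edges of a complete bipartite graph, which is full of $4$-cycles.

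#### Step 0: Assignments as edges of a graph of large girth

We identify the $2^m$ assignments with the edges of a graph that has about $2^{(1-\eta)m}$ vertices and no short cycles. The constant $\eta$ depends on $C$ but not on the clause width $k$, as a reduction from SETH requires. The vertices will be our points.

If we delete a falsifying edge, its endpoints become far apart. However, we cannot afford to inspect all the edges.

#### Step 1: Small views

We inspect small homomorphic images of the graph instead, which we call *views*. A view has size $2^{o(m)}$ and still has no short cycles. In the view for a clause, each edge determines the values of that clause's variables, so we can delete the edges that falsify it.

#### Step 2: From views to points

The point of a vertex lists the distances from its image to every vertex of every view, truncated at $C+1$. The $\ell_\infty$ distance between two points is then their largest truncated distance in any view. A satisfying assignment survives in every view and gives a pair at distance $1$.

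#### Step 3: Decoding

Two vertices may be close in every view without being adjacent. We show that the first edges of their short paths in the different views all come from one global edge. That edge satisfies every clause.

### Deeper technical overview

#### One graph with a view for every clause

Any $k$ bits of an edge must be visible in some small view. This includes the many bits that only describe an endpoint. Adding new bits to the vertices for each clause would make $\eta$ depend on $k$.

We avoid this by taking edges to be $2\times2$ matrices whose entries are built from multivariate polynomials. The bits of an assignment are values of these polynomials. Any $k$ evaluation points lie on a curve of low degree, and restricting to that curve gives a small view. The absence of short cycles depends only on the fact that a product of nonzero polynomials is nonzero, and this remains true on a curve.

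#### Origins of the ingredients

Our graphs are matrix versions of the algebraic graphs of large girth of Lazebnik and Ustimenko [LU95], which have also been studied over integral domains (see [UW13]). Similar coset constructions appear in [KO18]. The degree argument in Lemma 9 is the classical one for products of elementary matrices over a polynomial ring (see [Nag59]).

Passing a curve through several query points is a standard PCP technique [ALMSS98]. Lemma 10 is an easy, error-free relative of the divisibility lemma of Polishchuk and Spielman [PS94]. Step 2 is Fréchet's embedding. Graphs with few short cycles have been used before to prove hardness of large-stretch distance oracles, under other hypotheses [ABKZ22, ABF23]. We prove everything that we use.

### 1.1 Succinct roadmap

Section 2 states the reduction formally. Section 3 constructs the graph and its views. Section 4 defines the points and derives our results from a decoding lemma. Section 5 proves that lemma and bounds the running time.

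## 2 Preliminaries

### 2.1 Problem definition

A $C$-approximation algorithm for closest pair returns a pair whose distance is at most $C$ times the minimum. Algorithms may be randomized with bounded error. SETH [IP01] asserts that for every $\epsilon>0$ there is a $k$ such that $k$-SAT on $m$ variables has no algorithm running in time $O(2^{(1-\epsilon)m})$.

We assume that formulas have no empty or repeated clauses, and that $m$ is sufficiently large. Logarithms are base $2$. Hidden constants depend only on $C$ and on the parameter $r$ below.

**Main theorem.** Theorem 1 follows from this unconditional statement.

**Theorem 3.** *Fix integers $C\ge1$ and $r\ge2$, and let $\sigma=\sum_{j=1}^C j^r$. There is a deterministic algorithm that maps a CNF formula $\Phi$, with $m$ variables and width $k\le m$, to disjoint sets $S_1,S_2\subseteq\{0,\dots,C+1\}^d$ of size $N/2$ each, such that:*

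1. *$2^{3m/4}\le N\le 2^{(1-1/(4\sigma))m+o(m)}$ and $d\le2^{O(km^{1/r}\log m)}$.*
2. *If $\Phi$ is satisfiable, some pair in $S_1\times S_2$ has $\ell_\infty$ distance at most $1$.*
3. *If $\Phi$ is unsatisfiable, every two distinct points of $S_1\cup S_2$ have $\ell_\infty$ distance $C+1$.*

*The algorithm runs in time $N\cdot2^{O(km^{1/r}\log m)}$.*

*Remark.* For $r=2$, the dimension and the overhead remain $2^{o(m)}$ up to width $k=m^{1/3}$. Theorem 1 therefore needs only the weaker assumption that formulas of this width cannot be solved in time $2^{(1-\epsilon)m}$ for any $\epsilon>0$.

### 2.2 Table of parameters

| Term | Definition | Note |
|---|---|---|
| $q=2^b$ | least power of $2$ exceeding $(Cm+1)^{r+1}$ | $b=\Theta(\log m)$ |
| $\mathbb F$ | the field $\{\omega_0,\dots,\omega_{q-1}\}$ of size $q$ | elements are $b$-bit strings |
| $M(D)$ | $4b\sum_{j=1}^C(jD+1)^r$ | |
| $D$ | least positive integer with $M(D)\ge m$ | degree parameter |
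| $M$ | $M(D)$ | number of bits in an edge |
| $R$ | $\mathbb F[t_1,\dots,t_r]$ | |
| $R_j$ | polynomials in $R$ of degree at most $jD$ in each variable | $R_iR_j\subseteq R_{i+j}$ |

Since $M(D)=\Theta(bD^r)$, we have $D=\Theta((m/\log m)^{1/r})$. In particular, $D\le m$ and $D\to\infty$. By the minimality of $D$,
$$m\le M\le\Big(\frac D{D-1}\Big)^rM(D-1)\le(1+o(1))m. \tag{1}$$

We use one standard fact repeatedly. On a product grid with $s+1$ values per coordinate, every function is represented by exactly one polynomial of degree at most $s$ in each variable.

## 3 Matrices, Cosets and Views

### 3.1 Matrices

Let $z$ be a further variable. We compute modulo $z^{C+1}$ and represent each residue by a polynomial of $z$-degree at most $C$. We write $[z^j]w$ for the coefficient of $z^j$ in $w$. Define
$$G=\{I+zM_1+\dots+z^CM_C:\ M_j\text{ is a }2\times2\text{ matrix with entries in }R_j\}.$$

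For $i\in\{1,2\}$, let $X_i(a)$ be the identity matrix with $za$ placed in position $(i,3-i)$:
$$X_1(a)=\begin{pmatrix}1&za\\0&1\end{pmatrix},\qquad X_2(a)=\begin{pmatrix}1&0\\za&1\end{pmatrix}.$$
Let $K_i=\{X_i(a):a\in R_1\}$. Note that $X_i(a)$ fixes the standard column vector $e_i$.

**Proposition 4.** *$G$ is a group of order $2^M$, and each $K_i$ is a subgroup of order $q^{(D+1)^r}$. Each coset $gK_i$ has exactly one element whose matrix $M_1$ is zero in position $(i,3-i)$.*

*Proof.* The set $G$ is closed under multiplication because $R_iR_j\subseteq R_{i+j}$. Each element is the identity plus a nilpotent matrix, so it is invertible. Since $G$ is finite, it is a group. The orders follow from $\dim R_j=(jD+1)^r$ and $X_i(a)X_i(a')=X_i(a+a')$. Finally, right multiplication by $X_i(a)$ adds $a$ to position $(i,3-i)$ of $M_1$. ∎

#### Matrices as assignments

Describe $g\in G$ by listing, for each $j$, the values of the four entries of $M_j$ on the grid $\{\omega_0,\dots,\omega_{jD}\}^r$. This is a bijection from $G$ to $\{0,1\}^M$. The first $m$ bits define an assignment $x(g)$ to the variables of $\Phi$, and every assignment arises in this way.

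Each variable thus has a *location* $p\in\mathbb F^r$. Its value in $x(g)$ is one fixed bit of the matrix $g(p)$ obtained by substituting $t=p$.

### 3.2 Cosets

A *vertex of type $i$* is a coset $gK_i$. We think of $g\in G$ as an edge joining $gK_1$ and $gK_2$. Let $N$ be the total number of vertices of both types.

**Proposition 5.** $\ 3M/4\le\log N\le1+(1-1/(4\sigma))M$.

*Proof.* By Proposition 4, $\log N=1+M-b(D+1)^r$. Since $jD+1\le j(D+1)$, we have $4b(D+1)^r\le M\le4\sigma b(D+1)^r$. ∎

### 3.3 Views

A *curve* is a tuple $\varphi\in\mathbb F[u]^r$ of polynomials of degree at most $k$. The substitution $t=\varphi(u)$ is a ring homomorphism $\pi:R\to\mathbb F[u]$. We extend it coefficientwise to polynomials in $z$ and to matrices. Then $\pi(G)$ is a group with subgroups $\pi(K_i)=\{X_i(a):a\in\pi(R_1)\}$.

**Definition (Views).** There are two kinds of views, each with an associated curve.

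- *Line views.* For every $\tau\in\mathbb F^r$ and every coordinate direction, take the line that passes through $\tau$ in that direction. It adds $u$ to one coordinate of $\tau$. No element of $\pi(G)$ is forbidden.
- *Clause views.* For every clause $\Gamma$, let $p_1,\dots,p_k$ be the locations of its variables, with repetitions if necessary. For every $\tau\in\mathbb F^r$, take the unique curve with $\varphi(\omega_0)=\tau$ and $\varphi(\omega_s)=p_s$ for $1\le s\le k$. Substituting $u=\omega_s$ in $\pi(g)$ gives $g(p_s)$, so $\pi(g)$ determines whether $x(g)$ satisfies $\Gamma$. We call $\pi(g)$ *forbidden* if it does not.

Each view $V$ has a bipartite graph $H_V$. Its vertices of type $i$ are the cosets $f\pi(K_i)$, for $f\in\pi(G)$. Every $f$ that is not forbidden labels one edge, which joins $f\pi(K_1)$ and $f\pi(K_2)$.

The *image* of a vertex $v=gK_i$ in $H_V$ is $v_V=\pi(g)\pi(K_i)$. It does not depend on the representative $g$.

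**Claim 6 (Lines separate vertices).** *If $v_V=v'_V$ for every line view $V$, then $v=v'$.*

*Proof.* The two vertices have the same type $i$. Write $v=gK_i$, $v'=g'K_i$ and $h=g^{-1}g'$. On every line, $\pi(h)\in\pi(K_i)$.

Consider any $z$-coefficient of an entry of $h-I$, other than the coefficient of $z^1$ in position $(i,3-i)$. It vanishes on every line, and hence on $\mathbb F^r$. Its degree in each variable is at most $CD<q$, so it is zero. The remaining coefficient lies in $R_1$ because $h\in G$. Thus $h\in K_i$. ∎

## 4 Reduction to Closest Pair

### 4.1 From views to points

Let $\rho_V$ be the shortest-path distance in $H_V$, truncated at $C+1$. Vertices in different components are at distance $C+1$. This is a metric.

For each vertex $v$, define a point $y(v)$ with one coordinate for every view $V$ and every vertex $w$ of $H_V$:
$$y(v)_{V,w}=\rho_V(v_V,w).$$
The reduction outputs $S_i=\{y(v):v\text{ has type }i\}$ for $i=1,2$.

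**Claim 7.** *For all vertices $v,v'$, we have $\|y(v)-y(v')\|_\infty=\max_V\rho_V(v_V,v'_V)$.*

*Proof.* By the triangle inequality, $|\rho_V(v_V,w)-\rho_V(v'_V,w)|\le\rho_V(v_V,v'_V)$. Equality holds at $w=v_V$. ∎

Claims 6 and 7 show that $y$ is injective. Hence $S_1$ and $S_2$ are disjoint and have size $N/2$ each.

### 4.2 Correctness of the reduction

The following lemma is proved in Section 5.

**Lemma 8 (Main decoding lemma).** *Let $v\ne v'$ be vertices of any types. If $\rho_V(v_V,v'_V)\le C$ for every view $V$, then $\Phi$ is satisfiable.*

*Proof of Theorem 3.* The bounds on $N$ follow from Proposition 5 and (1). The dimension and running time are bounded in Section 5.4.

Suppose that $x(g)$ satisfies $\Phi$. Then $\pi(g)$ is not forbidden in any view, so the images of $gK_1$ and $gK_2$ are adjacent in every $H_V$. By Claim 7, their points are at distance $1$.

If $\Phi$ is unsatisfiable, Lemma 8 and Claim 7 show that any two distinct points are at distance greater than $C$. Their distance is therefore exactly $C+1$. ∎

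### 4.3 The lower bounds

*Proof of Theorem 1.* Fix $r\ge2$ and $\delta$ with $0\le\delta<1/(4\sigma-1)$. Suppose that either version of closest pair has a $C$-approximation in time $N^{1+\delta}\mathrm{poly}(d)$.

Run it on the output of Theorem 3. It returns a pair at distance at most $C$ if $\Phi$ is satisfiable, and it cannot do so otherwise. For every fixed $k$, this decides $k$-SAT in time
$$2^{(1+\delta)(1-1/(4\sigma))m+o(m)}.$$
The constant $(1+\delta)(1-1/(4\sigma))$ is less than $1$ and does not depend on $k$. This contradicts SETH.

For $r=2$ we have $\sigma\le C^3$, so $\delta=1/(4C^3)$ is admissible. If also $C=3$, then $\sigma=14$ and $4\sigma-1=55$. ∎

If we choose $r>1/\gamma$, then for each fixed $k$ the instances satisfy
$$\log d=o((\log N)^\gamma). \tag{2}$$

*Proof of Corollary 2.* For part 1, build the data structure on $S_1$ and query every point of $S_2$. Accept if some answer is within distance $C$ of its query. Only one query needs to succeed when $\Phi$ is satisfiable, and we never accept otherwise.

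For part 2, use the standard map from $y$ to the sequence $(y_s+3(C+1)s)_{s=1}^d$. In any two such sequences, entries with different indices are at least $2(C+1)$ apart. Their Hausdorff distance therefore equals $\|y-y'\|_\infty$. The discrete Fréchet distance is at least the Hausdorff distance, and matching equal indices shows that it is at most $\|y-y'\|_\infty$.

For part 3, take $r>1/\gamma$ and $\delta'=1/(4\sigma)$. By (2), $d^{1/p}=1+o(1)$. Since $\|y\|_\infty\le\|y\|_p\le d^{1/p}\|y\|_\infty$, the two cases have minimum distances at most $1+o(1)$ and at least $C+1$. A $C$-approximation distinguishes them. ∎

## 5 Decoding and Analysis

### 5.1 Roadmap

Throughout Sections 5.2 and 5.3, fix vertices $v=gK_i$ and $v'=g'K_{i'}$, and set
$$h=g^{-1}g',\qquad \alpha=h_{i,i'},\qquad \beta=h_{3-i,i'}.$$
Thus $\alpha$ and $\beta$ are the two entries in column $i'$ of $h$.

Lemma 9 shows that the first edge of a short path is given by a ratio of two coefficients of $\alpha$ and $\beta$. This ratio is a single global rational function, but it might be undefined at the locations of the variables. Lemma 10 uses the line views to show that it is a polynomial. The clause views then show that it defines a satisfying assignment.

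### 5.2 Tools for the analysis

**Lemma 9 (The first edge).** *Let $V$ be a view with substitution $\pi$. Suppose that a shortest path from $v_V$ to $v'_V$ has length $\ell$, where $1\le\ell\le C$. Write the label of its first edge as $\pi(g)X_i(a)$, with $a\in\pi(R_1)$. Then*
$$\deg_z\pi(\beta)=\ell-1\qquad\text{and}\qquad[z^\ell]\pi(\alpha)=a\cdot[z^{\ell-1}]\pi(\beta).$$

*Proof.* Let the vertices of the path have types $i_0,\dots,i_\ell$. These alternate, with $i_0=i$ and $i_\ell=i'$. Let $f_1,\dots,f_\ell$ be the labels of its edges.

The label of an edge belongs to the cosets at both of its ends. Hence there are $a_0,\dots,a_\ell\in\pi(R_1)$, with $a_0=a$, such that
$$f_1=\pi(g)X_{i_0}(a_0),\qquad f_{s+1}=f_sX_{i_s}(a_s)\quad(1\le s<\ell),\qquad \pi(g')=f_\ell X_{i_\ell}(a_\ell).$$
Consecutive edges are distinct, so $a_1,\dots,a_{\ell-1}$ are nonzero. Multiplying these identities gives
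$$\pi(h)=X_{i_0}(a_0)\cdots X_{i_\ell}(a_\ell). \tag{3}$$

Now work in $\mathbb F[u][z]$, without truncation. Define column vectors $w^{(\ell)}=e_{i_\ell}$ and $w^{(s)}=X_{i_s}(a_s)w^{(s+1)}$ for $0\le s<\ell$. Since $X_{i_\ell}(a_\ell)$ fixes $e_{i_\ell}$, equation (3) says that $w^{(0)}$ reduces to column $i'$ of $\pi(h)$ modulo $z^{C+1}$.

We claim that for $s=\ell,\ell-1,\dots,1$,
$$\deg_z w^{(s)}_{i_s}=\ell-s\qquad\text{and}\qquad\deg_z w^{(s)}_{3-i_s}<\ell-s, \tag{4}$$
where the zero polynomial has degree $-\infty$. This holds for $s=\ell$. For $s<\ell$, the definition gives
$$w^{(s)}_{i_s}=w^{(s+1)}_{i_s}+z\,a_s\,w^{(s+1)}_{i_{s+1}},\qquad w^{(s)}_{3-i_s}=w^{(s+1)}_{i_{s+1}}. \tag{5}$$
Let $1\le s<\ell$, and assume (4) for $s+1$. The first summand in (5) has degree less than $\ell-s-1$. The second has degree exactly $\ell-s$, because $a_s\ne0$ and $\mathbb F[u]$ has no zero divisors. The other entry has degree $\ell-s-1$. This proves (4).

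Finally, apply (5) with $s=0$. The entry $w^{(0)}_{3-i}$ has degree exactly $\ell-1$, and
$$w^{(0)}_i=w^{(1)}_i+z\,a\,w^{(0)}_{3-i},\qquad\deg_zw^{(1)}_i<\ell-1.$$
Both entries of $w^{(0)}$ have degree at most $\ell\le C$, so truncation does not change them. They are therefore $\pi(\alpha)$ and $\pi(\beta)$, and the lemma follows. ∎

**Lemma 10 (Division along lines).** *Let $P\in R_C$ and $0\ne Q\in R_{C-1}$. Suppose that in every line view with $\pi(Q)\ne0$, we have $\pi(P)=a\,\pi(Q)$ for some $a\in\mathbb F[u]$ of degree at most $D$. Then $P=AQ$ for some $A\in R_1$.*

*Proof.* We first find a large grid on which $Q$ has no zeros. Let $\Omega=\{\omega_0,\dots,\omega_{CD}\}$. The polynomial $\prod_{\omega\in\Omega^r}Q(t+\omega)$ is nonzero, and its degree in each variable is at most $CD(CD+1)^r<q$. It is therefore nonzero at some $\tau\in\mathbb F^r$. Then $Q$ has no zeros on $T=\tau+\Omega^r$.

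Let $A\in R_C$ be the polynomial that agrees with $P/Q$ on $T$. Consider a line in direction $s$ through a point of $T$. It contains $CD+1$ points of $T$, and $\pi(Q)\ne0$ on it. At these points $\pi(A)$ agrees with the polynomial $a$ from the hypothesis. Both have degree at most $CD$, so $\pi(A)=a$, which has degree at most $D$.

It follows that for $j>D$, the coefficient of $t_s^j$ in $A$ vanishes on the projection of $T$ to the other $r-1$ coordinates. This coefficient has degree at most $CD$ in each variable, so it is zero. As $s$ was arbitrary, $A\in R_1$.

Now $P-AQ$ lies in $R_C$ and vanishes on $T$. Hence it is zero. ∎

### 5.3 Proof of the main decoding lemma

*Proof of Lemma 8.* For each view $V$, let $\ell_V\le C$ be the distance from $v_V$ to $v'_V$, and fix a shortest path between them.

**The leading coefficient.** Since $v\ne v'$, Claim 6 gives a view with $\ell_V\ge1$. Lemma 9 shows that $\pi(\beta)\ne0$ in this view, so $\beta\ne0$. Let
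$$n=\deg_z\beta,\qquad Q=[z^n]\beta.$$
Then $Q$ is a nonzero element of $R_n$. Its degree in each variable is less than $q$, so we may fix $\tau\in\mathbb F^r$ with $Q(\tau)\ne0$.

Call a view *generic* if $\pi(Q)\ne0$. Every view whose curve passes through $\tau$ is generic.

**Paths in generic views.** In a generic view, $\deg_z\pi(\beta)=n$. We cannot have $\ell_V=0$, since that would imply $i=i'$ and $\pi(h)\in\pi(K_i)$, and hence $\pi(\beta)=0$. So Lemma 9 applies and gives $\ell_V=n+1$.

A generic view exists, so $n+1\le C$. Set $P=[z^{n+1}]\alpha$. Then $P\in R_C$ and $Q\in R_{C-1}$.

By Lemma 9, every generic view $V$ has an element $a_V\in\pi(R_1)$ such that
$$\pi(P)=a_V\,\pi(Q)\qquad\text{and}\qquad\pi(g)X_i(a_V)\text{ is not forbidden}. \tag{6}$$
The second property holds because this matrix labels the first edge of the path.

**A global edge.** In a line view, every element of $\pi(R_1)$ has degree at most $D$. By (6) and Lemma 10, $P=AQ$ for some $A\in R_1$. Define
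$$g^*=g\,X_i(A)\in G.$$

**Every clause is satisfied.** Let $\Gamma$ be a clause, and consider the clause view $V$ for $\Gamma$ and $\tau$. It is generic, and
$$a_V\,\pi(Q)=\pi(P)=\pi(A)\,\pi(Q).$$
Cancelling $\pi(Q)\ne0$ in $\mathbb F[u]$ gives $a_V=\pi(A)$. Thus $\pi(g^*)=\pi(g)X_i(a_V)$, which is not forbidden by (6). This means that $x(g^*)$ satisfies $\Gamma$.

The matrix $g^*$ does not depend on $\Gamma$, so $x(g^*)$ satisfies $\Phi$. ∎

### 5.4 Efficiency of the reduction

**Proposition 11.** *The dimension is $2^{O(km^{1/r}\log m)}$, and the points can be computed in time $N\cdot2^{O(km^{1/r}\log m)}$.*

*Proof.* There are at most $(2m+1)^k$ clauses, and $q=\mathrm{poly}(m)$. So the number of views is at most
$$\big(r+(2m+1)^k\big)q^r=2^{O(k\log m)}.$$

In any view, a polynomial in $\pi(R_j)$ has degree at most $rkjD$. Hence
$$|\pi(G)|\le q^{4C(rkCD+1)}=2^{O(km^{1/r}\log m)}.$$
The graph $H_V$ has at most $2|\pi(G)|$ vertices, which gives the bound on $d$.

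To construct $H_V$, compute a basis of each subspace $\pi(R_j)$ from the images of the monomials. The group $\pi(G)$ consists of all matrices $I+\sum_jz^jM_j$ in which $M_j$ has entries in $\pi(R_j)$. We can therefore list its elements, form the cosets, remove the forbidden edges, and compute all distances in time $\mathrm{poly}(|\pi(G)|,m)$.

Finally, list the $N$ vertices using the representatives from Proposition 4. This takes $\mathrm{poly}(m)$ time per vertex and does not require listing $G$. For each vertex and each view, compute the image and copy the corresponding row of the distance table. ∎

This completes the proof of Theorem 3.
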